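# Soliton resolution near the ground state for the radial energy-critical Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution, in the energy space and in continuous time, for all radial solutions of the focusing energy-critical NLS whose kinetic energy stays at most slightly above that of the ground state, in dimensions $d=3$ and $d\ge5$. More generally, every radial solution that stays near one bubble in a weak scale-invariant norm splits into a bubble and radiation, which may be large. For $d\geq7$ the scale and phase converge. For $d=3$ we show that multi-bubbles do not exist, and we determine exactly which power laws the scale can follow. This gives the full range expected by Ortoleva and Perelman.

## 1. Introduction

We study radial strong $\dot H^1(\mathbb R^d)$ solutions, with maximal forward interval $[0,T)$, of
$$iu_t+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\quad p=\tfrac{d+2}{d-2}.\tag{1.1}$$
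The energy $E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}$ is conserved. With $m=\frac{d-2}2$ and $r=|x|$, the ground state and its rescalings are
$$W=(d(d-2))^{m/2}(1+r^2)^{-m},\qquad W_\lambda=\lambda^{-m}W(\cdot/\lambda).$$
The soliton resolution conjecture predicts that a solution bounded in $\dot H^1$ satisfies
$$u(t)=\sum_{j=1}^Je^{i\theta_j(t)}W_{\lambda_j(t)}+u_L(t)+o_{\dot H^1}(1)\qquad(t\to T),\tag{1.2}$$
with continuous parameters and $\lambda_j/\lambda_{j+1}\to0$. If $T=\infty$, then $u_L=e^{it\Delta}u_+$ with $u_+\in\dot H^1$. If $T<\infty$, then $u_L=u^*\in\dot H^1$ is independent of $t$ and $\lambda_J\to0$.

### Previous results

For the radial critical wave equation the conjecture is a theorem (see [DKM2, JL]), and small type II blow-up [DKM1] was the first step towards it. For (1.1) it is open [JLX]. The following is known.

* If $E(u)\le E(W)$ and $\|\nabla u(0)\|_2\le\|\nabla W\|_2$, the solution scatters or converges to a ground state [KM, KV, DM, LZ].
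* For $d=3$ and energy slightly above $E(W)$, Nakanishi and Roy [NR] proved that a radial $H^1$ solution scatters, blows up in finite time, or eventually stays near the family $\{e^{i\theta}W_\lambda\}$. They left the dynamics in the last case open.
* For $d=3$, Ortoleva and Perelman [OP] constructed global solutions with $J=1$, $\lambda=t^\beta$ and $\theta=\alpha\log t$, for small $|\alpha|+|\beta|$. They suggested that all $\beta<1/2$ and $\alpha\in\mathbb R$ should occur (their $\nu$ is $-\beta$), and announced the finite-time rates $(T-t)^\beta$ for $\beta>3/2$.
* For $d=3$, Schmid [Sc] constructed a continuum of finite-time rates. T. Kim [K1] constructed smooth solutions with $\beta=2,4,6,\dots$.
* Two-bubble solutions exist for $d\geq6$ [J, JLX].

### New results

Throughout, $d=3$ or $d\ge5$, and all solutions are radial.

**Theorem 1 (one-bubble resolution).** *There is $\delta_0=\delta_0(d)>0$ with the following property. Suppose that for each $t$ near $T$ there are $\lambda_0(t),\theta_0(t)$ with*
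$$\sup_{r<\rho}\,r^m\big|u(t,r)-e^{i\theta_0}W_{\lambda_0}(r)\big|\le\delta_0,\qquad\lambda_0\le\rho/4.\tag{1.3}$$
*Here either $\rho=\infty$, or $\rho$ is a fixed positive number, $T<\infty$ and $u$ is bounded in $\dot H^1$. Then (1.2) holds with $J=1$, and with $C^1$ parameters satisfying*
$$\int^T(\lambda_t^2+\lambda^2\theta_t^2)\,dt<\infty.\tag{1.4}$$

There is no restriction on the energy. Hypothesis (1.3) is weaker than closeness in $\dot H^1$. By (1.5) below, it is also necessary for (1.2) with $J=1$.

**Theorem 2 (resolution above the threshold).** *There is $\eta_0=\eta_0(d)>0$ such that (1.2) holds with $J\le1$ in each of the following cases.*

*(a) $\limsup_{t\to T}\|\nabla u(t)\|_2<\|\nabla W\|_2+\eta_0$.*

*(b) $d=3$, $u(0)\in H^1$, $E(u)<E(W)+\eta_0$ and $T=\infty$.*

**Theorem 3 (asymptotic stability).** *If $d\ge7$, then under the hypotheses of Theorem 1 we have $T=\infty$ and*
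$$u(t)=e^{i\theta_\infty}W_{\lambda_\infty}+e^{it\Delta}u_++o_{\dot H^1}(1)$$
*for some constants $\lambda_\infty>0$ and $\theta_\infty$.*

**Theorem 4 (dimension three).** *Let $d=3$. Put $\tau=t$ if $T=\infty$, and $\tau=T-t$ if $T<\infty$.*

*(a) No solution satisfies (1.2) with $J\ge2$.*

*(b) If (1.2) holds with $J=1$, then $\int^T\lambda(t)\,\tau^{-3/2}\,dt<\infty$.*

*(c) Let $\alpha,\beta\in\mathbb R$. A solution satisfying (1.2) with $J=1$ and*
$$\lambda=\tau^\beta(1+o(1)),\qquad\theta=\alpha\log\tau+o(1)$$
*exists with $T=\infty$ if and only if $\beta<1/2$, and with $T<\infty$ if and only if $\beta>1/2$. Its radiation can be taken arbitrarily small in $\dot H^1$.*

We do not prove the conjecture for general large solutions, and we do not treat $d=4$ or nonradial data. Theorem 4(c) is a statement in the energy space. It does not include the $\dot H^2$ and pointwise bounds of [OP].

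### Method

The main difficulty is that $\lambda(t)$ and $\theta(t)$ are unknown and may drift without bound, so no fixed linearized operator approximates the flow. We remove the bubble by a first-order transformation. We then prove a scale-invariant smoothing estimate that is uniform over all slowly varying $(\lambda,\theta)$ (Proposition 3.3).

Such transformations are familiar for Schrödinger maps [GKT, GNT]. Estimates uniform in a varying scale were obtained for 2-equivariant Schrödinger maps in [BPT]. Here there is no self-dual structure, and the transformed operator is nonlocal, non-selfadjoint and unstable. Kato smoothing for the linearization at a fixed $W$ in $d=3$ appears in [K1]. A wave analogue of Theorem 4(a) is due to Shen [Sh], and a parabolic analogue of Theorem 3 is in [CMR].

### Notation

We write $\|\cdot\|$ for the norm of $L^2((0,\infty),dr)$ and $L^aL^2$ for the corresponding space-time norms. The norm of $L^2(\mathbb R^d)$ is $\|\cdot\|_2$, and spatial integrals without limits are over $\mathbb R^d$. The smooth nonincreasing cutoff $\chi$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

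We use Hardy's inequalities freely, as well as the radial inequality $\|r^mh\|_\infty^2\lesssim\|h/r\|_2\|\nabla h\|_2$. By density, for radial $h\in\dot H^1$,
$$\lim_{r\to0}r^mh(r)=0,\qquad\lim_{t\to\infty}\big(\|r^{-1}e^{it\Delta}h\|_2+\|r^me^{it\Delta}h\|_\infty\big)=0.\tag{1.5}$$

## 2. Removing the bubble

Let $U=W^{p-1}$, $U_\lambda=W_\lambda^{p-1}$, $\Lambda=m+r\partial_r$, and
$$L_+=-\Delta-pU,\qquad L_-=-\Delta-U,\qquad Lh=L_+\operatorname{Re}h+iL_-\operatorname{Im}h.$$
Then $L_-W=L_+\Lambda W=0$ and $\Lambda W=m\frac{1-r^2}{1+r^2}W$. Define
$$A_\lambda h=r^{m+1/2}W_\lambda\,\partial_r(h/W_\lambda)=r^{m+1/2}\Big(\partial_r+\frac{2mr}{\lambda^2+r^2}\Big)h,\qquad A=A_1.$$
With $\phi=r^{m+1/2}W$, conjugation by $r^{m+1/2}$ turns $L_-$ into $(-\partial_r-\phi'/\phi)(\partial_r-\phi'/\phi)$. Reversing the two factors gives
$$AL_-=(P+V)A,\qquad P=-\partial_r^2+\frac{\mu^2-1/4}{r^2},\quad\mu=|m-1|,\tag{2.1}$$
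where
$$V=V_0-\frac{4m(m-1)}{(1+r^2)^2},\qquad V_0=\frac{4m}{r^2(1+r^2)}.$$
We realize $P$ as the radial operator $-\Delta$ in dimension $d'=2\mu+2$, conjugated by $r^{(d'-1)/2}$. Since $d\neq4$, we have $\mu\ge\frac12$ and $d'\ge3$.

### The inverse of $A_\lambda$

Fix a smooth radial $Z\ge0$, compactly supported in $1<r<2$, with $\int ZW=1$. Then $\int Z\Lambda W<0$. Let $\nu$ be the probability measure on $(1,2)$ induced by $ZW\,dx$. The unique solution of $A_\lambda h=q$ with $\int hZ(\cdot/\lambda)=0$ is
$$S_\lambda q(r)=W_\lambda(r)\int_1^2\!\int_{\lambda r_1}^r\frac{q(r')\,dr'}{r'^{\,m+1/2}W_\lambda(r')}\,d\nu(r_1),\qquad S=S_1.$$
Since $\phi\sim r^{m+1/2}\langle r\rangle^{-2m}$ and $m\geq\frac12$,
$$r^{m+1/2}|S_\lambda q(r)|\lesssim\int_0^{r+2\lambda}\min(1,r/r')\,|q(r')|\,dr'\lesssim r^{1/2}\|q\|_{L^2(0,r+2\lambda)}.\tag{2.2}$$
Hardy's inequalities then give, uniformly in $\lambda$,
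$$\|A_\lambda h\|\lesssim\|h\|_{\dot H^1}\lesssim\|A_\lambda h\|+\lambda^{-m-2}\Big|\int hZ(\cdot/\lambda)\Big|.\tag{2.3}$$
They also show that $\mathcal Mq(r):=\frac r{\lambda^2+r^2}\int_0^{r+4\lambda}|q|\,dr'$ satisfies
$$\|\mathcal Mq\|\lesssim\|q\|,\qquad\|r^{-1}\mathcal Mq\|_{L^2(0,R)}\lesssim\|q/r\|_{L^2(0,R+4\lambda)}.\tag{2.4}$$

### The linear terms

Put $\ell(h)=-\int hL_-Z\big/\int Z\Lambda W$ and
$$B_+q=Vq-(p-1)\big(Uq+U'r^{m+1/2}Sq\big),\qquad B_-q=Vq+\ell(Sq)A\Lambda W.$$
By (2.1),
$$(P+B_+)q=AL_+Sq,\qquad(P+B_-)q=A\big(L_-Sq+\ell(Sq)\Lambda W\big).\tag{2.5}$$
Define the real-linear operators
$$Bq=B_+\operatorname{Re}q+iB_-\operatorname{Im}q,\qquad B_{\lambda,\theta}q=\lambda^{-2}e^{i\theta}\big[B(e^{-i\theta}q(\lambda\,\cdot))\big](\cdot/\lambda),$$
and the weights $w_\lambda=r^{-1}\langle r/\lambda\rangle^{-3/4}$, $w=w_1$. We have $A\Lambda W=-4mr(1+r^2)^{-2}\phi$. Also $r^{m+1/2}|Sq|\lesssim\langle r\rangle^{9/4}\|\langle r\rangle^{-7/4}q\|$ by (2.2). Hence
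$$\|w^{-1}(B_\pm-V_0)q\|\lesssim\|\langle r\rangle^{-7/4}q\|,\qquad\|w_\lambda^{-1}B_{\lambda,\theta}q\|\lesssim\|w_\lambda q\|.\tag{2.6}$$
Applying $\lambda\partial_\lambda$ or $\partial_\theta$ to the coefficients and kernels preserves these bounds. So for $|\log\lambda|\le1$,
$$\|w^{-1}(B_{\lambda,\theta}-B)q\|\lesssim(|\log\lambda|+|\theta|)\,\|wq\|.\tag{2.7}$$

### Function spaces

On a time interval $I$, let $X(I)$ consist of the $q\in C(I;L^2)$ with
$$\|q\|_X=\|q\|_{L^\infty L^2}+\|q/r\|_{L^2L^2}<\infty,$$
and let $X'(I)=r^{-1}L^2L^2+L^1L^2$.

If $q\in X$ solves $iq_t=Pq+F$ in distributions on $r>0$, with $F\in X'$, then Duhamel's formula holds. To see this, test against $(1-\chi(r/\varepsilon))\psi$, where $\psi=e^{-itP}\psi_0$ and $\psi_0\in C_c^\infty(0,\infty)$. Since $|\psi|+r|\psi_r|\lesssim r$, the cutoff error is $O(\varepsilon^{1/2})$.

The Kato smoothing estimate in dimension $d'\ge3$ [KY] therefore gives
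$$\|q\|_{X(I)}\lesssim\|q(t_0)\|+\|F\|_{X'(I)}\qquad(t_0\in I).\tag{2.8}$$

### Modulation

Assume (1.3) on a time interval. The implicit function theorem gives locally unique parameters $(\log\lambda,\theta)$, within $O(\delta_0)$ of $(\log\lambda_0,\theta_0)$ with phases taken modulo $2\pi$, such that
$$u=Q+\epsilon,\qquad Q=e^{i\theta}W_\lambda,\qquad\int\epsilon\,Z(\cdot/\lambda)=0.\tag{2.9}$$
Only local uniform closeness is needed, because $\lambda$-derivatives fall on $Z$. Bubbles that are close in the norm of (1.3) have close parameters, and $u\in C_t\dot H^1$ with $u_t\in C_t\dot H^{-1}$. Hence $\lambda$ and $\theta$ are $C^1$. Set
$$q=A_\lambda u=A_\lambda\epsilon,\qquad\kappa=\sup_{\lambda<r<2\lambda}r^m|\epsilon|,\qquad p_0=\min(1,p-1),$$
so that $\epsilon=S_\lambda q$.

**Lemma 2.1.** *The function $q$ lies in $X$ locally in time, and*
$$|\lambda\lambda_t|+\lambda^2|\theta_t|\lesssim\kappa\lesssim\lambda\|q/r\|_{L^2(0,4\lambda)},\tag{2.10}$$
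$$iq_t=Pq+B_{\lambda,\theta}q+N_1+N_2,\tag{2.11}$$
*where $N_1=-A_\lambda[f(u)-f(Q)-f'(Q)\epsilon]$ and*
$$|N_1|\lesssim\frac{|r^m\epsilon|^{p_0}+|r^m\epsilon|^{p-1}}{r^2}\,(|q|+\mathcal Mq),\qquad|N_2|\lesssim\frac\kappa{r^2}\,\mathcal Mq.\tag{2.12}$$

*Proof.* Locally in time, $\nabla f(u)\in L_{t,x}^{2(d+2)/(d+4)}$. Kato smoothing, Strichartz estimates and the Christ–Kiselev lemma give $r^{-1}\nabla u\in L^2_{t,x}$ locally in time. Hence $q\in X$ locally.

Let $ds=dt/\lambda^2$, $\tilde\epsilon=e^{-i\theta}\lambda^m\epsilon(\lambda\,\cdot)$ and $\mathcal N(g)=f(1+g)-1-f'(1)g$. Then
$$\tilde\epsilon_s=-iL\tilde\epsilon+iW^p\mathcal N(\tilde\epsilon/W)+\Big(\frac{\lambda_s}\lambda\Lambda-i\theta_s\Big)(W+\tilde\epsilon).\tag{2.13}$$
Pairing with $Z$ gives $\lambda_s/\lambda=\ell(\operatorname{Im}\tilde\epsilon)+O(\kappa^2)$ and $\theta_s=O(\kappa)$. With (2.2) this proves (2.10).

By symmetry it suffices to check the rest at a time when $(\lambda,\theta)=(1,0)$. There
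$$iq_t=AL\epsilon+N_1+i\lambda_t\Big(A\Lambda W-\frac{4mr}{(1+r^2)^2}\,r^{m+1/2}\epsilon\Big).$$
By (2.5), this is (2.11) with
$$|N_2|\lesssim\kappa\,r(1+r^2)^{-2}\big(\kappa+r^{m+1/2}|\epsilon|\big).$$
The bound on $N_2$ now follows from (2.2).

Finally put $g=\epsilon/Q$. Then $q=r^{m+1/2}Qg_r$ and $N_1=-r^{m+1/2}Q\,\partial_r(U\mathcal N(g))$. The bound on $N_1$ follows from (2.2) and
$$|D\mathcal N(g)|\lesssim|g|^{p_0}+|g|^{p-1},\qquad|U'|\lesssim\frac{rU}{1+r^2},\qquad W\lesssim r^{-m}.\qquad∎$$

## 3. The linear estimate

### 3.1 No embedded eigenvalues

The next lemma is the radial case of a theorem of T. Kim [K2]. We include a short proof.

**Lemma 3.1.** *Let $k>0$. There are no smooth real radial functions $a,c$ that are positive for large $r$, decay exponentially with their derivatives, and satisfy $-L_+a=k^2c$ and $-L_-c=k^2a$.*

*Proof.* Put $I(r)=\int_r^\infty aW\,r'^{\,d-1}dr'$. The second equation gives
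$$r^{d-1}W^2(c/W)'=-k^2I,$$
so $I(0)=0$. Let $r_0\ge0$ be the largest zero of $I$. On $(r_0,\infty)$ we have $I>0$, so $c/W$ decreases to $0$, and hence $c>0$ there.

Let $\psi$ solve $-L_+\psi=W$ with $\psi(r_0)=\psi'(r_0)=0$. It grows at most polynomially, so Green's formula gives
$$0=I(r_0)=k^2\int_{r_0}^\infty c\,\psi\,r^{d-1}dr.$$
We reach a contradiction by showing that $\psi>0$ on $(r_0,\infty)$.

Write $r=\tan(\varphi/2)$ and $\psi=Wy(\varphi)$. The equation becomes
$$y''+(d-1)\cot\varphi\;y'+d\,y=\Sigma,\qquad\Sigma=\tfrac14\cos^{-4}(\varphi/2).$$
Differentiating it gives
$$\big(\sin^{d+1}\varphi\,(y'/\sin\varphi)'\big)'=\sin^d\varphi\;\Sigma'>0.$$
At the initial point, both $y'/\sin\varphi$ and $\sin^{d+1}\varphi\,(y'/\sin\varphi)'$ are nonnegative (as limits if $r_0=0$). Hence $y'>0$ and $y>0$ afterwards. ∎

### 3.2 Frozen parameters

Let $\mathcal DF(t)=-i\int_{-\infty}^te^{-i(t-t')P}F(t')\,dt'$. For $\operatorname{Im}\omega\geq0$ let $R(\omega)=(P-\omega-i0)^{-1}$. We use three standard facts.

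First, the kernel of $e^{-itP}$ has modulus $\frac{\sqrt{rr'}}{2|t|}\big|J_\mu(\frac{rr'}{2|t|})\big|\lesssim rr'|t|^{-3/2}$, because $\mu\ge\frac12$. Since $\|rw_\lambda\|=C\lambda^{1/2}$,
$$\|w_\lambda e^{-itP}w_{\lambda'}\|_{L^2\to L^2}\lesssim(\lambda\lambda')^{1/2}|t|^{-3/2}.\tag{3.1}$$

Second, the kernel of $R(k^2)$ is $\frac{i\pi}2\sqrt{rr'}J_\mu(kr_<)H^{(1)}_\mu(kr_>)$, where $r_<=\min(r,r')$ and $r_>=\max(r,r')$. It is continuous in $\omega=k^2$, including at $0$, and
$$|R(\omega;r,r')|\lesssim\min(r,r',|\omega|^{-1/2}).\tag{3.2}$$

Third, we use the resolvent estimate of [BPST, Theorem 2.1] in dimension $d'\ge3$. If $\mathcal V\in C^1(0,\infty)$, $0\le r^2\mathcal V\le C$ and $(r\mathcal V)'\le0$, then
$$\sup_{\omega\notin\mathbb R}\|r^{-1}(P+\mathcal V-\omega)^{-1}r^{-1}\|_{L^2\to L^2}<\infty.\tag{3.3}$$
This applies to $\mathcal V=0$ and to $\mathcal V=V_0$.

**Lemma 3.2.** *If $w^{-1}F\in L^2(\mathbb R;L^2)$, then*
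$$\|w^{-1}F\|_{L^2L^2}\lesssim\|w^{-1}(F-B\mathcal DF)\|_{L^2L^2}.$$

*Proof.* Take the time Fourier transform of $(F,\bar F)$. Given $\omega\in\mathbb R$ and $F_1,F_2\in wL^2$, put
$$q_1=-R(\omega)F_1,\quad q_2=-\overline{R(-\omega)}F_2,\quad F_\pm=F_1\pm F_2,\quad q_\pm=q_1\pm q_2,$$
where the bar conjugates the kernel. By Plancherel it suffices to prove, uniformly in $\omega$,
$$\sum_\pm\|w^{-1}F_\pm\|\lesssim\sum_\pm\|w^{-1}(F_\pm-B_\pm q_\pm)\|.\tag{3.4}$$

*Step 1: reduction to a homogeneous equation.* By (3.2) and (3.3), the operator $wR(\omega)w$ and its adjoint are uniformly bounded and strongly continuous. For nonreal $\omega$,
$$R(\omega)F=(P+V_0-\omega)^{-1}\big(F+V_0R(\omega)F\big).$$
So (3.3) and a passage to the limit give (3.4) with $V_0$ in place of $B_\pm$.

By (2.6), (3.2) and dominated convergence, the operators $w^{-1}(B_\pm-V_0)R(\omega)w$ are Hilbert–Schmidt. They are norm continuous in $\omega$ and tend to $0$ as $|\omega|\to\infty$.

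A normalized sequence violating (3.4) therefore has bounded $\omega$ and a nonzero weak limit. The limit satisfies $F_\pm=B_\pm q_\pm$, and so
$$(P+B_\pm)q_\pm=\omega q_\mp.$$
Since $rw\in L^2$, we have $rF_j\in L^1(dr)$. By (3.2), $q_1$ and $q_2$ are bounded.

Let $a=Sq_+$ and $b=Sq_-$. By (2.2) they lie in $H^1_{\rm loc}(\mathbb R^d)$, and $r^{m+1/2}(|a|+|b|)\lesssim\langle r\rangle$. By (2.5),
$$L_+a=\omega b+c_1W,\qquad L_-b=\omega a+c_2\Lambda W\tag{3.5}$$
for some constants $c_1,c_2$. A possible multiple of $W$ in the second equation vanishes, as one sees by pairing with $Z$. The origin has zero capacity, so (3.5) holds on $\mathbb R^d$, and $a,b$ are smooth.

We will show that $a\in\mathbb C\Lambda W$ and $b\in\mathbb CW$. Orthogonality to $Z$ then gives $a=b=0$, so $F_\pm=0$, which is a contradiction.

*Step 2: the case $\omega=0$.* Pair the two equations in (3.5) with $\Lambda W$ and $W$, respectively, over $|x|<r$. Up to constants, the boundary terms are $r^{m+1/2}(q_+\Lambda W-aA\Lambda W)$ and $\phi q_-$. Hence
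$$c_j\int_{|x|<r}W\Lambda W=O(r^{1/2-m})\qquad(r\to\infty,\ j=1,2).$$
The integral tends to $-\infty$ if $d=3$, and to $-\|W\|_2^2$ if $d\ge5$. So $c_1=c_2=0$. The regular radial solutions of $L_+a=0$ and $L_-b=0$ are multiples of $\Lambda W$ and $W$.

*Step 3: the case $\omega\ne0$.* By the symmetry $(F_1,F_2,\omega)\mapsto(\bar F_2,\bar F_1,-\omega)$, we may assume $\omega=k^2$ with $k>0$. The functions $\tilde a=a+c_2\Lambda W/\omega$ and $\tilde b=b+c_1W/\omega$ solve (3.5) with $c_1=c_2=0$. Thus $y=\frac12r^{m+1/2}(\tilde a+\tilde b,\ \tilde a-\tilde b)$ satisfies
$$y''=\big(\operatorname{diag}(-k^2,k^2)+O(r^{-2})\big)y$$
with a real symmetric matrix.

By Levinson's theorem there is a basis of solutions asymptotic, with their derivatives, to $e^{\pm ikr}(1,0)$ and $e^{\pm kr}(0,1)$. Three of these do not occur in $y$:

* The mode $e^{kr}$ is absent because $y$ grows at most polynomially.
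* It follows that $q_1=y_1'+o(1)$. The resolvent kernel gives $q_1=Ce^{ikr}+o(1)$, so the mode $e^{-ikr}$ is absent.
* The flux $\operatorname{Im}(\bar y\cdot y')$ is constant and vanishes at $r=0$, so the mode $e^{ikr}$ is absent.

So $y$ is a multiple of the real solution $e^{-kr}((0,1)+o(1))$. Lemma 3.1, applied to a multiple of $(\tilde a,-\tilde b)$, forces $y=0$. ∎

### 3.3 Varying parameters

**Proposition 3.3.** *There is $\delta_1>0$ with the following property. Let $\lambda>0$ and $\theta$ be Lipschitz on $I=[t_0,t_1]$, with $|\lambda\lambda_t|+\lambda^2|\theta_t|\le\delta_1$. If $q\in X(I)$ solves $iq_t=Pq+B_{\lambda,\theta}q+G$, then*
$$\|q\|_{X(I)}\le C_d\big(\|q(t_0)\|+\|q(t_1)\|+\|G\|_{X'(I)}\big).$$
*If $I=[t_0,\infty)$ and the parameters are eventually constant, the same holds without the term $\|q(t_1)\|$.*

*Proof.* Extend $\lambda,\theta$ as constants outside $I$. Write $B_t=B_{\lambda(t),\theta(t)}$ and $\|F\|_*=\|w_{\lambda(t)}^{-1}F\|_{L^2(\mathbb R;L^2)}$. We claim that
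$$\|F\|_*\lesssim\|F-B_t\mathcal DF\|_*\qquad\text{whenever }\|F\|_*<\infty.\tag{3.6}$$

Let $\eta$ be small and $\delta_1=\eta^2$. Put $s(t)=\int_0^t\lambda^{-2}dt'$. Choose a real $\psi\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\psi(\cdot-j)^2=1$, and set $\psi_j(t)=\psi(\eta s(t)-j)$.

*Step 1: a commutator bound.* We show that
$$\Big(\sum_j\|w_{\lambda(t)}[\psi_j,\mathcal D]F\|_{L^2L^2}^2\Big)^{1/2}\lesssim\eta^{1/2}\|F\|_*.\tag{3.7}$$
By (3.1) and Minkowski's inequality, it suffices to bound the operator on $L^2(\mathbb R)$ with kernel
$$\mathcal H(t,t')=\frac{(\lambda(t)\lambda(t'))^{1/2}}{|t-t'|^{3/2}}\min\big(1,\eta|s(t)-s(t')|\big).$$
The function $\Gamma=\lambda^2/\eta$ is 1-Lipschitz, and $\eta s_t=1/\Gamma$. So the minimum is at most $2\min(1,|t-t'|/\Gamma(t))$, and the same holds with $\Gamma(t')$. Take the geometric mean of these two bounds. With $h(x)=\min(x,1/x)^{1/4}$ we get
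$$\mathcal H(t,t')\lesssim\frac{\eta^{1/2}}{|t-t'|}\,h\Big(\frac{\Gamma(t)}{|t-t'|}\Big)\,h\Big(\frac{\Gamma(t')}{|t-t'|}\Big).$$
Where $2^k\le|t-t'|<2^{k+1}$, this is at most $C\eta^{1/2}2^{-k}h_k(t)h_k(t')$, with $h_k=h(2^{-k}\Gamma)$. We have $\sum_kh_k^2\lesssim1$ pointwise. By Young's inequality and Cauchy–Schwarz,
$$|\langle\mathcal Hg_1,g_2\rangle|\lesssim\eta^{1/2}\sum_k\|h_kg_1\|_{L^2_t}\|h_kg_2\|_{L^2_t}\lesssim\eta^{1/2}\|g_1\|_{L^2_t}\|g_2\|_{L^2_t}.$$
This proves (3.7).

*Step 2: freezing the parameters.* On $I_j=\{|\eta s-j|\le2\}$, the functions $\log\lambda$ and $\theta$ vary by $O(\eta)$. Let $\lambda^j$ and $B^j$ be the values of $\lambda$ and $B_t$ at a point of $I_j$. After scaling and a phase rotation, Lemma 3.2 gives
$$\|\psi_jF\|_*\lesssim\big\|w_{\lambda^j}^{-1}(\psi_jF-B^j\mathcal D\psi_jF)\big\|_{L^2(\mathbb R;L^2)}.$$
Times outside $I_j$ are at distance $\gtrsim(\lambda^j)^2/\eta$ from $\operatorname{supp}\psi_j$. By (2.6) and (3.1), they contribute $O(\eta^{1/2})\|\psi_jF\|_*$. On $I_j$ we write
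$$\psi_jF-B^j\mathcal D\psi_jF=\psi_j(F-B_t\mathcal DF)+\psi_j(B_t-B^j)\mathcal DF+B^j[\psi_j,\mathcal D]F.$$
Sum the squares over $j$, and use (2.6)–(2.8) and (3.7). The result is
$$\|F\|_*\lesssim\|F-B_t\mathcal DF\|_*+\eta^{1/2}\|F\|_*,$$
which gives (3.6) for small $\eta$.

*Step 3: conclusion.* Let $q^0$ solve $iq^0_t=Pq^0+G$ with $q^0(t_0)=q(t_0)$, and let $F=1_IB_tq$. Then $q=q^0+\mathcal DF$ on $I$. The function $F-B_t\mathcal DF$ vanishes before $t_0$ and equals $B_tq^0$ on $I$. After $t_1$ it equals
$$-B_te^{-i(t-t_1)P}\big(q(t_1)-q^0(t_1)\big).$$
By (3.6) and (2.8), $\|F\|_*$ is bounded by the desired right side. Since $r\le w_\lambda^{-1}$, one more application of (2.8) finishes the proof. If $I=[t_0,\infty)$, the last region is absent. ∎

## 4. Proof of Theorems 1 and 2

**Proposition 4.1.** *Let $\delta_0$ be small, depending only on $d$. Suppose that (1.3) holds and $\|u\|_{\dot H^1}\le M$ on a compact interval $I$. Then*
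$$\|q/r\|_{L^2(I;L^2)}+\|r(iq_t-Pq)\|_{L^2(I;L^2)}\le C(M)\big(1+|I|^{1/2}/\rho\big).$$

*Proof.* Treat $r<\rho$ and $r\ge\rho$ separately. By (2.12) and (2.4),
$$\|r(N_1+N_2)\|\le C_d\,\delta_0^{p_0}\|q/r\|+C(M)/\rho.$$
By (2.10), Proposition 3.3 applies to (2.11), and the first term on the right can be absorbed. This bounds $q/r$. The other bound follows from (2.6). ∎

### Proof of Theorem 1

If $\rho=\infty$, Hardy's inequality gives $\int|\epsilon|^{p+1}\lesssim\delta_0^{p-1}\|\nabla\epsilon\|_2^2$. Energy conservation then bounds $u$ in $\dot H^1$.

So in both cases Proposition 4.1 shows that $q/r$ and $r(iq_t-Pq)$ lie in $L^2L^2$ up to time $T$. Now (2.10) gives (1.4). By (2.8), $e^{itP}q(t)$ converges in $L^2$ as $t\to T$.

*Case $T=\infty$.* The asymptotic formula for the free evolution in $\mathbb R^{d'}$ gives
$$q(t)=t^{-1/2}e^{ir^2/4t}\,\Xi(r/t)+o_{L^2}(1)$$
for some $\Xi\in L^2$. For radial $u_+\in\dot H^1$, the same formula in $\mathbb R^d$ applies to $\nabla u_+$. It shows that $r^{m+1/2}\partial_re^{it\Delta}u_+$ has an expansion of the same form, with profile $c_d\,\xi^{m+3/2}\hat u_+(\xi/2)$ and $c_d\ne0$. Choose $u_+$ so that this profile equals $\Xi$.

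By (1.5), both terms on the right of (2.3) tend to $0$ for $h=\epsilon(t)-e^{it\Delta}u_+$. This proves (1.2).

*Case $T<\infty$.* Here $q(t)\to q_T$ in $L^2$, and by (1.4) the scale has a limit $\lambda_T$.

Suppose $\lambda_T>0$. Then $\theta$ converges too. Applying (2.3) to $\epsilon(t)-S_{\lambda_T}q_T$ shows that $u(t)$ converges in $\dot H^1$, which contradicts maximality. So $\lambda\to0$.

The operator $A_0=r^{m+1/2}(\partial_r+2m/r)$ satisfies $\|A_0h\|=\|r^{m+1/2}h_r\|$, by integration by parts. Its range contains $C_c^\infty(0,\infty)$. Hence $q_T=A_0u^*$ for some radial $u^*\in\dot H^1$. By dominated convergence, $A_{\lambda(t)}u^*\to q_T$. Applying (2.3) and (1.5) to $\epsilon(t)-u^*$ gives (1.2). ∎

### Proof of Theorem 2

In case (b), [NR, Theorem 1.1] says that $u$ either scatters or eventually stays within $O(\eta_0^{1/2})$ of $\{e^{i\theta}W_\lambda\}$ in $\dot H^1$. In the second case Theorem 1 applies.

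For (a), call the $L_{t,x}^{2(d+2)/(d-2)}$ norm the scattering norm. We use the stability lemma stated in [KV, §1] and the following two results.

* **Compactness.** Let $u_n$ be radial solutions on intervals $I_n\ni t_n$, with $\limsup_n\sup_{I_n}\|\nabla u_n\|_2\le\|\nabla W\|_2$. If their scattering norms on both sides of $t_n$ tend to infinity, then a subsequence of $u_n(t_n)$ converges in $\dot H^1$ modulo scaling. This is the Palais–Smale condition of [KV, §3], proved for $d\geq3$ at the critical kinetic energy. In the radial class that level is $\|\nabla W\|_2^2$, by [KM, KV].
* **Threshold classification** [KM, KV, DM, LZ]. A radial solution with $E\le E(W)$ and $\|\nabla u(0)\|_2\le\|\nabla W\|_2$ either equals some $e^{i\theta}W_\lambda$ or scatters in at least one time direction.

Let $\mathcal K$ be the set of radial solutions $v$ with $\sup_t\|\nabla v\|_2\le\|\nabla W\|_2$ and infinite scattering norm in both directions. By compactness and stability, their values form a compact set modulo scaling. We claim that $\mathcal K=\{e^{i\theta}W_\lambda\}$.

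It suffices to exclude $E(v)>E(W)$, which we do by the rigidity argument of [KM]. In that case
$$\int\big(|\nabla v|^2-|v|^{p+1}\big)=(p+1)\Big(E(v)-\tfrac1d\|\nabla v\|_2^2\Big)\ge c>0.$$
Define a length $l(t)$ by $\int e^{-r/l}|\nabla v|^2=\frac12\int|\nabla v|^2$.

We may assume that $l$ is bounded for $t\ge0$. Indeed, if it is not, rescale at times $t_n$ with $l(t_n)=\max_{[0,t_n]}l\to\infty$, pass to the limit, and reverse time.

The energy tails of $v(t)$ are then uniformly small for $t\geq0$. For large $R$, the localized virial identity gives
$$\frac d{dt}\operatorname{Im}\int\chi(r/R)\,\bar v\,x\cdot\nabla v\ge c.$$
The integral is $O(R^2)$, so the forward lifespan is finite. By compactness and local existence, $l\to0$ at its endpoint, and so $\|\chi(r/R)v\|_2\to0$ there. The time derivative of this norm is $O(1/R)$. Letting $R\to\infty$ gives $v=0$, a contradiction. The claim follows.

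If (a) failed for every $\eta_0$, there would be nonscattering solutions $u_n$ that do not satisfy (1.2) with $J=1$ and, after a time translation, obey $\sup_{t\geq0}\|\nabla u_n\|_2\le\|\nabla W\|_2+1/n$. By Theorem 1, there are times $t_n$ at which $u_n$ is at distance $\gtrsim\delta_0$ from $\{e^{i\theta}W_\lambda\}$ in $\dot H^1$. We can choose them so late that the scattering norm on $[0,t_n]$ exceeds $n$. Compactness and stability then produce an element of $\mathcal K$ that is not a ground state. This contradicts the claim. ∎

## 5. Proof of Theorem 3

We use a normal form in the spirit of [GNT]. Work in the variables of (2.13), and write $'=d/ds$. Put
$$\mathbf p=(\log\lambda,\theta),\qquad n(s)=\|\langle r\rangle^{-2}\tilde\epsilon\|_2.$$
By (2.2), (2.4) and Proposition 4.1, $n\in L^2(ds)$. Pairing (2.13) with $Z$ gives $|\mathbf p'|\lesssim n$. Since $r^{-m}W\in L^1(\mathbb R^d)$ for $d\geq7$, Theorem 1, (1.5) and dominated convergence give
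$$\int W|\tilde\epsilon|\to0\qquad(t\to T).\tag{5.1}$$

For $R\ge0$ put $\chi_R=\min(R,1)\,\chi(r/\max(R,1))$, and define
$$\mathbf b(s,R)=\Big(\int(1-\chi_R)W\operatorname{Re}\tilde\epsilon,\ \int(1-\chi_R)\Lambda W\operatorname{Im}\tilde\epsilon\Big),\qquad\mathbf b_0=\mathbf b(\cdot,0).$$
We compute $\mathbf b_0'$ from (2.13).

* The term $L\tilde\epsilon$ drops out.
* Since $p\le2$, we have $|\mathcal N(g)|\lesssim|g|^2$. So the nonlinear term contributes $O(n^2)$.
* Each of $W$, $\Lambda W$, $\Lambda^2W$ is a nonzero multiple of $W$ plus $O(\langle r\rangle^{-d})$, and $\int\langle r\rangle^{-d}|\tilde\epsilon|\lesssim n$. So, after integration by parts, each integral of $\tilde\epsilon$ that multiplies $\mathbf p'$ is a linear function of $\mathbf b_0$ plus $O(n)$.

Thus $\mathbf b_0'=M(\mathbf b_0)\mathbf p'+O(n^2)$, where the matrix $M$ is affine and $M(0)=\|W\|_2^2\operatorname{diag}(-1,1)$. At late times,
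$$\mathbf p'=M(\mathbf b_0)^{-1}\mathbf b_0'+O(n^2).$$

It remains to integrate the first term. By (2.13) and the bound $U+|\tilde\epsilon|^{p-1}\lesssim r^{-2}$, for $R\ge1$ we have
$$|\partial_R\mathbf b|\lesssim\int_R^{2R}|\tilde\epsilon|\,dr,\qquad|\partial_s\mathbf b|\lesssim n\Big(R^{1-m}+\int_R^\infty r|\tilde\epsilon|\,dr\Big).$$
For $R\le1$ both derivatives are $O(n)$. Since $m\ge\frac52$,
$$\|r\tilde\epsilon\|_{L^2(1,\infty)}\lesssim n,\qquad\|r^2\tilde\epsilon\|_{L^2(1,\infty)}\lesssim\|\tilde\epsilon\|_{\dot H^1}.$$
By Hardy's inequality, both $\partial_R\mathbf b$ and $\partial_s\mathbf b$ have $L^2(dR)$ norm $O(n)$.

Apply Stokes' theorem to the one-form $M(\mathbf b)^{-1}d\mathbf b$ on $[s_1,s_2]\times[0,R]$, and let $R\to\infty$. This gives
$$|\mathbf p(s_2)-\mathbf p(s_1)|\lesssim\int_{s_1}^{s_2}n^2\,ds+\sum_{j=1,2}\int W|\tilde\epsilon(s_j)|.$$
By (5.1), $\mathbf p$ converges. In particular $\lambda\not\to0$, so $T=\infty$ by Theorem 1. ∎

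## 6. Dimension three: restrictions

From now on $d=3$, so $P=-\partial_r^2$ with the Dirichlet condition. Put
$$v=ru,\qquad\mathcal F(v)=r^{-4}|v|^4v,\qquad z=3^{1/4}\lambda^{1/2}e^{i\theta},\qquad\Phi=\frac r{\sqrt{\lambda^2+r^2}}.$$
Then $iv_t+v_{rr}+\mathcal F(v)=0$, $rQ=z\Phi$, and
$$q=v_r-\frac{\Phi'}\Phi v,\qquad\frac{v(r)}{\Phi(r)}=z+\int_1^2\!\int_{\lambda r_1}^r\frac q\Phi\,dr'\,d\nu(r_1).\tag{6.1}$$

### Proof of Theorem 4(a)

Suppose $J\ge2$, and write $Q_j=e^{i\theta_j}W_{\lambda_j}$. Take $t_n\to T$. Translate time and rescale to obtain solutions $u_n$ with $\lambda_2(0)=1$.

Consider times $t\geq0$ up to which $\lambda_2$ stays in $[\frac12,2]$. By (1.2) and (1.5), uniformly over such times,
$$\lambda_1\to0,\qquad\sup_{r\le R}r^{1/2}|u_n-Q_1-Q_2|\to0\quad\text{for every }R.\tag{6.2}$$

For large $n$ these times include a fixed interval $[0,c]$. Otherwise, along a subsequence, $\lambda_2$ would reach $\frac12$ or $2$ at times $c_n\to0$. (At a finite blow-up time $\lambda_2\to0$, so this exit happens first.) Since $\partial_tu_n$ is bounded in $\dot H^{-1}$, the sequences $u_n(0)$ and $u_n(c_n)$ would have the same weak limit. By (6.2) these limits are bubbles of different scales, a contradiction.

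By (6.2), hypothesis (1.3) holds on $[0,c]$ with the bubble $Q_1$ and a small fixed $\rho$. Proposition 4.1 gives
$$\sup_n\int_0^c\|q_n/r\|^2dt<\infty.$$
On the other hand, fix $t\in[0,c]$. Every weak limit point of $q_n(t)$ has the form $\partial_r(re^{i\vartheta}W_l)$ with $l\in[\frac12,2]$. This function does not vanish at $r=0$, so $\|q_n(t)/r\|\to\infty$. Fatou's lemma gives a contradiction. ∎

### Proof of Theorem 4(b)

Fix $\chi_*\in C_c^\infty(\frac12,1)$ with integral $1$, and set
$$\operatorname{av}g=\tau^{-1/2}\int_0^\infty g(t,r)\,\chi_*(r/\sqrt\tau)\,dr.$$
Below, $\sup$ is taken over $\sqrt\tau/2<r<\sqrt\tau$. Integration by parts shows that, at each time and for any $c\in\mathbb C$,
$$|\partial_t\operatorname{av}g|\lesssim\tau^{-1}\sup|g-c|+\sup|ig_t+g_{rr}|.\tag{6.3}$$

Theorem 1 applies, and its scale agrees with the given one up to a factor $1+o(1)$. By (1.4) and Cauchy–Schwarz, $\lambda=o(\sqrt\tau)$. Hence (6.1), (1.2) and (1.5) give
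$$\sup|v-z|\lesssim\tau^{3/4}\|q/r\|+o(1)|z|,\qquad\sup|u|^4=o(1/\tau).$$
So $y=\operatorname{av}v$ satisfies
$$|z|\lesssim|y|+\tau^{3/4}\|q/r\|,\qquad\tau^{1/4}|y_t|\lesssim\|q/r\|+o(1)\,\tau^{-3/4}|y|.$$
Now use Hardy's inequality
$$\int_{\tau_0}^{\tau_1}|y|^2\tau^{-3/2}d\tau\lesssim|y(\tau_0)|^2\tau_0^{-1/2}+\int_{\tau_0}^{\tau_1}|y_\tau|^2\tau^{1/2}d\tau.$$
The boundary term is bounded, because $|v|\lesssim r^{1/2}$. Absorbing the $o(1)$ term and using $q/r\in L^2L^2$, we get $\int^T|z|^2\tau^{-3/2}dt<\infty$. ∎

This also proves the "only if" parts of Theorem 4(c).

## 7. Dimension three: all admissible power laws

Let $\beta\ne\frac12$, $\gamma_0=\beta/2$ and $\gamma=\gamma_0+i\alpha$. For $t>0$ put
$$\sigma=t^{\gamma_0-1/4},\qquad y=r/\sqrt t,\qquad b=|8\gamma_0-2|,\qquad c=\min(\tfrac12,8/b).$$
The *singular end* is the end where $\sigma\to0$. It is $t=0$ if $\beta>\frac12$, and $t=\infty$ if $\beta<\frac12$. We prescribe the radiation there, as in [JLR], and solve away from that end. Constants may now depend on $\gamma$ and on the number $\delta$ below.

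### 7.1 The unstable mode

We recall from [DM] that $-iL$ has Schwartz eigenfunctions $Y_\pm$ with eigenvalues $\pm e_0$, where $e_0>0$. There are real-linear functionals $\mathsf a_\pm$, given by pairing with Schwartz functions, such that
$$\mathsf a_\pm(Y_\pm)=1,\qquad\mathsf a_\pm(Y_\mp)=0,\qquad\mathsf a_\pm(-iLh)=\pm e_0\,\mathsf a_\pm(h).$$
They vanish on $\ker L=\operatorname{span}_{\mathbb R}(\Lambda W,iW)$. On the subspace $\mathsf a_+=\mathsf a_-=0$, the form $\langle Lh,h\rangle$ is equivalent to the squared $\dot H^1$ distance from $h$ to $\ker L$. The linearized flow conserves this form.

Choose $Y\in Y_++\ker L$ with $\int YZ=0$, and put
$$\mathsf a[q]=\mathsf a_+\big(e^{-i\theta}\lambda^{1/2}(S_\lambda q)(\lambda\,\cdot)\big).$$
By (2.2), $|\mathsf a[q]|\lesssim\lambda\|w_\lambda q\|$.

**Lemma 7.1.** *In Proposition 3.3, the term $\|q(t_1)\|$ may be replaced by $|\mathsf a[q(t_1)]|$.*

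*Proof.* Normalize $t_1=0$ and $(\lambda,\theta)(0)=(1,0)$, and keep the parameters constant afterwards. For $t\ge0$ solve
$$h_t=-iLh-\mathsf a[q(0)]\,e^{e_0t}\,1_{[0,1]}(t)\,Y,\qquad h(0)=Sq(0).$$
Then $\mathsf a_+(h)=0$ for $t\ge1$, so $h$ stays bounded in $\dot H^1$ modulo $\ker L$. Add to $h(t)$ the element of $\ker L$ that makes it orthogonal to $Z$, and apply $A$.

By (2.5), this extends $q$ to a solution that is bounded in $L^2$, with an extra source of $L^1L^2$ norm $O(|\mathsf a[q(0)]|)$. The extension lies in $X$ locally in time, by Kato smoothing for $\nabla h$. The first part of Proposition 3.3 shows that $q\in X([t_0,\infty))$. The second part then gives the estimate. ∎

When we solve backward in time, we use the time-reversed lemma, with $\mathsf a$ and $Y$ defined from $\mathsf a_-$ and $Y_-$.

### 7.2 The radiation profile

**Lemma 7.2.** *For every $\delta>0$ there are smooth functions $h(t,r)$ and $K(t,r)$ with the following properties for small $\sigma$.*

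1. *$h(t,0)=3^{1/4}t^\gamma$, and $|h_r|\lesssim t^{\gamma_0-1}r$ for $y\le2$.*
2. *$\|h_r\|\le\delta$ and $\|(h-K)_r\|\lesssim\sigma$.*
3. *Both $K$ and $\mathcal E=ih_t+h_{rr}+\mathcal F(K)$ vanish for $y\le1$, and $\|\mathcal E_r\|\lesssim\sigma^5/t$.*
4. *For $y\ge1$, $\ r^{-4}\big(|K|+r|K_r|+\sigma r^{1/2}\big)^4\lesssim\sigma^c/t$.*

*Proof.* The even function
$$H=3^{1/4}t^\gamma\,{}_1F_1\big(-\gamma;\tfrac12;\tfrac{iy^2}4\big)$$
solves $iH_t+H_{rr}=0$. By the classical asymptotics of Kummer's function, $t^{-\gamma}H=\Psi_1(y)+e^{iy^2/4}\Psi_2(y)$ for $y\geq1$. Here $\Psi_1$ and $\Psi_2$ have differentiable asymptotic expansions in the powers $y^{2\gamma-2j}$ and $y^{-2\gamma-1-2j}$, respectively, with $j\geq0$.

One of these two parts may have infinite energy. We cut it off and add nonlinear corrections. Use the variables
$$\begin{array}{lllll}\beta>\frac12:&\vartheta=t,&\xi=r,&\varsigma=2\gamma,&\Pi=1;\\[2pt]\beta<\frac12:&\vartheta=1/t,&\xi=r/t,&\varsigma=-2\gamma-1,&\Pi=t^{-1/2}e^{ir^2/4t}.\end{array}$$
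In both cases $\xi^2/\vartheta=y^2$ and $\xi^b=\sigma^4y^b$. The part in question has an expansion $\Pi\sum_jc_j\vartheta^j\xi^{\varsigma-2j}$. Let $K_0$ be its truncation at a large index $j_0$.

For $v=\Pi k$, the equation $iv_t+v_{rr}+\mathcal F(v)=0$ becomes, in the two cases,
$$ik_\vartheta+k_{\xi\xi}+\xi^{-4}|k|^4k=0,\qquad-ik_\vartheta+k_{\xi\xi}+\vartheta^4\xi^{-4}|k|^4k=0.$$
Let $\sum_j\vartheta^jf_j(\xi)$ be the formal solution with $f_0=c_0\xi^\varsigma\chi(\xi/\rho_0)$. Put $K_1=\Pi\sum_{j\le j_0}\vartheta^jf_j$.

In the recursion for $f_{j+1}$, each nonlinear term gains a factor $\xi^b$ over the linear one. By induction, $f_j$ is supported in $\xi\le2\rho_0$ and
$$f_j=\xi^{\varsigma-2j}\big(c_j+O(\xi^b)\big)\qquad(\xi>0).$$
The error bound persists under powers of $\xi\partial_\xi$.

Consider $\mathcal R=(i\partial_t+\partial_r^2)(K_1-K_0)+\mathcal F(K_1)$. Only terms of order $j\ge j_0$ remain in it, and each carries the factor $\xi^b$. For large $j_0$ it follows that
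$$|\mathcal R|+\sqrt t\,|\mathcal R_r|\lesssim\sigma^4t^{\gamma_0-1}y^{-1}\qquad(y\ge1).$$

Define
$$K=(1-\chi(y))K_1,\qquad h=H+(1-\chi(y))(K_1-K_0).$$
Property 1 is clear. For $1\le y\le2$ we have $K_1-K_0=O(\sigma^4t^{\gamma_0})$ and $\mathcal F(K_1)=O(\sigma^4t^{\gamma_0-1})$, also after applying $t\partial_t$ and $r\partial_r$. Together with the bound on $\mathcal R$, this gives property 3.

The function $h-K$ has the form $t^\gamma G(y)$ with $G'\in L^2$, so $\|(h-K)_r\|\lesssim\sigma$. By dominated convergence, $\|K_r\|$ tends at the singular end to $\|f_0'\|$ in the first case and to $\frac12\|\xi f_0\|$ in the second. This limit is $O(\rho_0^{b/4})$. So property 2 holds for small $\rho_0$.

Finally,
$$|K|+r|K_r|\lesssim r^{1/2}\xi^{b/4}1_{\xi\le2\rho_0}\lesssim r^{1/2}\min(1,\sigma y^{b/4}).$$
Since $y^{-2}\min(1,\sigma^4y^b)\le\sigma^c$ for $y\geq1$, property 4 follows. ∎

### 7.3 A priori estimates

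Fix $\delta\ll\delta_0$. Fix $c'\in(0,c)$ such that $\omega(t)=t^{\gamma_0}\sigma^{c'}$ is a nonconstant power of $t$. Fix $t_*$ with $\sigma(t_*)$ small, and let $t_n$ tend to the singular end. For a solution decomposed as in (2.9), put
$$e=q-h_r,\qquad\zeta=\operatorname{av}(v-h),\qquad\Theta=(\Theta_1,\Theta_2)=\Big(\frac{\mathsf a[q]}{\sigma^{1+c}},\ \frac\zeta\omega\Big).$$
The average is taken with $\tau=t$, and $\mathbb R\times\mathbb C$ carries the maximum norm.

For $|\Theta^0|\le2$, prescribe at time $t_n$
$$z=3^{1/4}t_n^\gamma+\omega\Theta^0_2,\qquad u=Q+S_\lambda h_r+\sigma^{1+c}\Theta_1^0\,e^{i\theta}\lambda^{-1/2}Y(\cdot/\lambda).$$
Solve towards $t_*$. Let $I$ be an interval from $t_n$ to some $t$ on which $|\Theta|\le3$ and
$$\|e\|\le\sigma,\qquad|z-h(\cdot,0)|\le\tfrac12|h(\cdot,0)|.\tag{7.1}$$
On $I$ we have $\lambda\sim\sigma^2\sqrt t$, and $\|\epsilon\|_{\dot H^1}\le C\delta$ with an absolute constant $C$. By (2.2) and property 1,
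$$\sup_{y\le1}r^{1/2}|\epsilon|\lesssim\sigma,\qquad\|q/r\|_{L^2(0,2\sqrt t)}\lesssim\|e/r\|+\sigma t^{-1/2}.\tag{7.2}$$
Splitting at $y=1$, we also get
$$\|w_\lambda h_r\|\lesssim\lambda^{1/2}t^{\gamma_0-1}+\lambda^{3/4}t^{-7/8}\lesssim\sigma^{3/2}t^{-1/2},\qquad|\mathsf a[h_r]|\lesssim\sigma^{7/2}.\tag{7.3}$$

The function $e$ solves $ie_t=Pe+B_{\lambda,\theta}e+G_1+G_2$, where
$$G_1=B_{\lambda,\theta}h_r+N_2+1_{y<1}N_1,\qquad G_2=1_{y\ge1}N_1+\partial_r\mathcal F(K)-\mathcal E_r.$$

*Estimate of $G_1$.* On $y\geq1$, (2.12) and (2.10) bound the $L^2$ norm of $rN_2$ by $C\kappa t^{-1/2}\lesssim\sigma^2\|q/r\|_{L^2(0,2\sqrt t)}$. For the other terms use (2.4), (2.6), (2.12), (7.2) and (7.3). Altogether,
$$\|rG_1\|\lesssim\sigma\|e/r\|+\sigma^{3/2}t^{-1/2}.$$

*Estimate of $G_2$.* In this paragraph all norms are over $y\ge1$. There $\Phi'/\Phi\lesssim\sigma^4/r$ and $U_\lambda+r|U_\lambda'|\lesssim\sigma^4/t$. Hence
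$$\|N_1+\partial_r\mathcal F(v)\|\lesssim\sigma^4/t.$$
Let $D=v-K$. Then $D_r=e+(h-K)_r+(\Phi'/\Phi)v$ has norm $O(\sigma)$, and $|D(\sqrt t)|\lesssim\sigma t^{1/4}$. So $|D|\lesssim\sigma r^{1/2}$ and $\|D/r\|\lesssim\sigma$. Moreover,
$$|\partial_r(\mathcal F(v)-\mathcal F(K))|\lesssim r^{-4}\big(|K|+r|K_r|+|D|\big)^4\big(|D_r|+|D|/r\big).$$
Properties 3 and 4 now give $\|G_2\|\lesssim\sigma^{1+c}/t$.

The function $\sigma$ is a power of $t$ that increases along the evolution. So Lemma 7.1 and (7.3) yield, after absorbing the term $\sigma\|e/r\|$,
$$\|e\|_{X(I)}\lesssim\sigma(t)^{1+c}.\tag{7.4}$$

*The parameters.* Insert $q=h_r+e$ into (6.1), and use $|1/\Phi-1|\le\lambda/r$. For $\frac12<y<1$ this gives
$$v-h=z-3^{1/4}t^\gamma+O(t^{\gamma_0}\sigma^c).$$
In that region $|\mathcal F(v)|\lesssim t^{\gamma_0-1}\sigma^4$. By (6.3),
$$|z-3^{1/4}t^\gamma-\zeta|+t|\zeta_t|\lesssim t^{\gamma_0}\sigma^c=\omega\,\sigma^{c-c'}.\tag{7.5}$$
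Estimates (7.4) and (7.5) strictly improve (7.1). Also $\Theta(t_n)=\Theta^0+o(1)$ as $n\to\infty$, by (7.3) and the same use of (6.1) at the initial time.

Next, (7.2) and the $\dot H^1$ bound give $r^{1/2}|\tilde\epsilon|\lesssim\sigma\langle r\rangle^{1/2}$. Applying $\mathsf a_\pm$ to (2.13), we obtain
$$\lambda^2\partial_t\,\mathsf a[q]=\pm e_0\,\mathsf a[q]+O(\sigma^2).\tag{7.6}$$
The sign is the one that gives growth along the evolution.

Finally, the solution cannot blow up while these bounds hold. Indeed,
$$\|u\|_\infty^2\lesssim\|\nabla u\|_2\,\|r^{-1}\nabla u\|_2,\qquad\|r^{-1}\nabla u\|_2\lesssim\|q/r\|+\lambda^{-1}.\tag{7.7}$$
So (7.4) bounds $u$ in $L_t^4L_x^\infty$, hence in $L^{10}_{t,x}$, on compact subintervals of $(0,\infty)$.

### 7.4 Proof of existence in Theorem 4(c)

We have $\lambda^2|\sigma_t|/\sigma\lesssim\sigma^4$. By (7.6), $|\Theta_1|$ strictly increases along the evolution whenever $1\le|\Theta_1|\le3$. For $\Theta_2$ we use (7.5) and distinguish two cases.

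* If $\omega$ decreases along the evolution, then $|\Theta_2|$ also strictly increases whenever $1\le|\Theta_2|\le3$. Let $\Theta^0$ range over the whole ball of radius $2$.
* If $\omega$ increases, set $\Theta_2^0=0$. Then $|\Theta_2|$ cannot reach $1$. Let only $\Theta_1^0$ vary, and disregard $\Theta_2$ in the next paragraph.

Suppose that every choice of $\Theta^0$ led to $|\Theta|\ge1$ by time $t_*$. By transversality, the first such time depends continuously on $\Theta^0$. The value of $\Theta$ at that time is then a continuous nonvanishing map on the ball. On the boundary it equals $\Theta^0+o(1)$, because there the first such time is $t_n$. This contradicts Brouwer's theorem.

So for large $n$ there is a solution $u_n$ satisfying $|\Theta|<1$, (7.1), (7.4) and (7.5) between $t_n$ and $t_*$.

On compact time intervals, $u_n$ is bounded in $L^\infty\dot H^1\cap L^4L^\infty$ by (7.7). Also $\partial_tu_n$ is bounded in $L^\infty\dot H^{-1}$, and the parameters are uniformly Lipschitz. A subsequence converges, weakly at each time, to a distributional solution $u$ with the same bounds. Since $\nabla f(u)\in L^1_{t,\rm loc}L^2_x$, it is a strong solution. It satisfies (2.9) and
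$$\|u-Q\|_{\dot H^1}\le C\delta,\qquad\lambda^{1/2}e^{i\theta}=t^\gamma\big(1+O(\sigma^{c'})\big).$$

If $\beta<\frac12$, apply Theorem 1 as $t\to\infty$. If $\beta>\frac12$, then $u(t)$ has no $\dot H^1$ limit as $t\to0$, because $Q(t)\rightharpoonup0$ while $\|u-Q\|_{\dot H^1}\le C\delta$. In that case apply Theorem 1 to $\overline{u(t_*-t)}$, having started the construction with $-\alpha$ in place of $\alpha$.

In both cases we obtain the required laws, with radiation of norm at most $C\delta$. ∎
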